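# Near-optimal learning of approximately low-rank sequence models from conditional samples

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time algorithm that learns an *arbitrary* distribution $p$ on strings of length $T$ from conditional samples, with error governed by how far $p$ is from low rank. If $p$ is within total variation distance $\eta$ of a hidden Markov model with $S$ states, or of any rank-$S$ distribution, the learned model has Kullback–Leibler error $\tilde O(\eta T)+\varepsilon$, where $\tilde O$ hides one logarithm. We show that error $\Omega(\eta T)$ is unavoidable with fewer than exponentially many queries. The algorithm also gives an $\tilde O(T)$-factor approximation in Hellinger distance. If $p$ is only within $\kappa$ nats *per token* of a rank-$S$ distribution, it achieves $\tilde O(\kappa^{1/3})$ nats per token, independently of $T$. Earlier polynomial-time guarantees for this class assume exact low rank.

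The method adapts the robust peeling idea that Chen, Duman Keles, Halikias, Musco, Musco, and Persson introduced for hierarchical matrices. We remove one token at a time and solve a regression problem on a fresh, oversampled sketch, so that inherited error grows by only a factor $1+O(1/T)$ per level.

## 1 Introduction

Learning a hidden Markov model (HMM) from independent samples is at least as hard as learning parity with noise [MR06]. Kakade, Krishnamurthy, Mahajan, and Zhang [KKMZ23] therefore proposed letting the learner choose a prefix and sample its continuation. An autoregressive language model offers this kind of access, so the problem also serves as a model of distillation and of model stealing. The known algorithms use only the following property of HMMs.

**Definition 1.1.** Let $p$ be a distribution on $\Sigma^T$, where $|\Sigma|\ge2$. Its *$t$-th unfolding* is the matrix $P_t(h,f)=p(hf)$, indexed by prefixes $h\in\Sigma^t$ and suffixes $f\in\Sigma^{T-t}$. We say $p$ has *rank $S$* if every unfolding has rank at most $S$.

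Every HMM with $S$ states has rank $S$, even if its transitions vary with time. The algorithms of [KKMZ23] learn rank-$S$ distributions from exact conditional probabilities, and from conditional samples under an additional "fidelity" condition. Liu and Moitra [LM25] removed that condition. They learn every rank-$S$ distribution to total variation distance $\varepsilon$ in time $\operatorname{poly}(T,S,|\Sigma|,1/\varepsilon)$.

These theorems assume that the rank is exactly $S$, which a trained model will not satisfy. Golowich, Liu, and Shetty [GLS25] allow approximation error for a different class, in which matrices of *logits* have low rank. Their tolerance is inverse polynomial in the model parameters. For HMMs and rank-$S$ distributions, we know of no efficient guarantee beyond what might be extracted by treating an inverse-polynomial perturbation as sampling error.

### 1.1 Formal problem setup

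A *conditional query* submits a prefix $h$ of positive probability and receives a token drawn from $p(\cdot\mid h)$. An *explicit model* is a distribution with a polynomial-size description, from which one can sample and evaluate probabilities in polynomial time without further queries. Time is measured in operations on real numbers.

**Problem 1.2.** Given conditional queries to an arbitrary distribution $p$ on $\Sigma^T$ and a rank parameter $S$, find an explicit model $\hat p$ whose error is bounded in terms of the distance from $p$ to rank $S$.

We measure error by $\mathrm{KL}(p\|\hat p)$, the excess log-loss of $\hat p$ on strings from $p$. We write $\mathrm{TV}$ for total variation distance and $\mathrm H^2(p,q)=\sum_x(\sqrt{p(x)}-\sqrt{q(x)})^2$. Recall that $\mathrm{TV}^2\le \mathrm H^2\le\mathrm{KL}$. The distance of a single unfolding from rank $S$ is

$$\eta_t=\min_{\operatorname{rank}Q\le S}\ \sum_{h,f}|P_t(h,f)-Q(h,f)|.$$

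### 1.2 Main results

**Theorem 1.3.** *Fix $S$ and $\varepsilon\in(0,1)$, and let $\lambda=\ln(TS|\Sigma|/\varepsilon)$. There is an algorithm that uses $\operatorname{poly}(T,S,|\Sigma|,1/\varepsilon)$ time and conditional queries and, for every $p$, returns an explicit model $\hat p$ with*

$$\mathbb E\,\mathrm{KL}(p\|\hat p)\le O(\lambda)\sum_{t=1}^{T-1}\eta_t+\varepsilon .$$

*Moreover, for every rank-$S$ distribution $q$,*

$$\mathbb E\,\mathrm{KL}(p\|\hat p)\le O(\lambda)\cdot\min\{T\cdot\mathrm{TV}(p,q),\ T^2\cdot \mathrm H^2(p,q)\}+\varepsilon .$$

Markov's inequality gives the same bounds, up to constants, with probability $99/100$. Three cases are worth noting.

- If $p$ has rank $S$, we recover polynomial-time learnability as in [LM25].
- If $p$ is $\eta$-close in total variation to an HMM, the excess log-loss per token is $O(\lambda\eta)+\varepsilon/T$. This is informative for inverse-*logarithmic* $\eta$.
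- In Hellinger distance, the algorithm is an $O(T\sqrt\lambda)$-factor approximation, up to arbitrarily small additive error.

For long strings, closeness in total variation is a strong hypothesis. The next theorem assumes only a small error per token.

**Theorem 1.4.** *Let $\kappa\in(0,1/2]$ be given, and suppose $\mathrm{KL}(p\|q)\le\kappa T$ for some rank-$S$ distribution $q$. With $\operatorname{poly}(T,S,|\Sigma|,1/\kappa)$ time and conditional queries, one can find an explicit model with*

$$\tfrac1T\,\mathbb E\,\mathrm{KL}(p\|\hat p)= O\big(\kappa^{1/3}\ln(S|\Sigma|/\kappa)\big).$$

For comparison, the short-memory predictors of Sharan, Kakade, Liang, and Valiant [SKLV18] need no queries. Their tables, however, have size $|\Sigma|^{O(\log S/\gamma)}$ for per-token error $\gamma$.

The dependence of Theorem 1.3 on total variation is optimal up to the factor $\lambda$.

**Theorem 1.5.** *Let $\eta\in(0,1)$, $\Sigma=\{0,1\}$, and $T=2k+1\ge3$. For every learner making at most $2^{k-1}$ conditional queries, there is a distribution $p$ with $\mathbb E\,\mathrm{KL}(p\|\hat p)\ge\eta T/9$ that is within total variation distance $\eta$ of rank one and has $\eta_t\le\eta$ for all $t$. This holds even if queries return exact conditional probabilities.*

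Two limitations should be stated. First, our models generate strings from right to left. Remark 5.8 gives a left-to-right model, with a weaker approximation factor. Second, when the *output* error is also measured in total variation, we obtain $O(\sqrt{\lambda T\eta}+\sqrt\varepsilon)$, and we do not know whether $O(\eta)$ is achievable.

**Organization.** Section 2 describes peeling for sequence models and the obstacles to making it robust. Section 3 explains how we overcome them. Section 4 states the algorithm, and Section 5 proves Theorems 1.3 and 1.4. Section 6 proves the lower bound.

## 2 Peeling a Sequence Model

Let $\pi_t$ be the law of the first $t$ tokens under $p$, and let $\mu_t$ be the law of the remaining tokens. All functions of a prefix are considered on the support of $\pi_t$. For a suffix $f$ with $\mu_t(f)>0$, define

$$r_f(h)=\frac{p(f\mid h)}{\mu_t(f)} .$$

This is the density, relative to $\pi_t$, of the prefix given the suffix. It satisfies $\mathbb E_{h\sim\pi_t}r_f(h)=1$ and $\mathbb E_{f\sim\mu_t}r_f(h)=1$.

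Until Section 5.4 we assume that queries return the vector $p(\cdot\mid h)$ exactly. We can then sample from $p$ and evaluate $p(f\mid h)$.

### 2.1 Exact low rank

Suppose we know $r_f$. The probability that the token preceding $f$ is $\sigma$ equals

$$\theta(\sigma)=\mathbb E_{h\sim\pi_t}\big[\mathbf 1\{h_t=\sigma\}\,r_f(h)\big].$$

Having seen that token, we can peel it off. For $h\in\Sigma^{t-1}$,

$$r_{\sigma f}(h)=\frac{p(\sigma\mid h)\,r_f(h\sigma)}{\theta(\sigma)}. \tag{2.1}$$

The recursion starts from the empty suffix, for which $r\equiv1$. If $p$ has rank $S$, the functions $r_f$ at each level span at most $S$ dimensions. The recursion can then be carried out on coefficient vectors.

### 2.2 Peeling in the presence of error

In general we hold an approximation $w$ to $r_f$. After applying (2.1), we must project it back to a low-dimensional family. This causes two difficulties.

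First, for a nearest-point projection in $\ell_1$, the triangle inequality only shows that the error at most doubles at each level. Liu and Moitra avoid this by projecting in relative entropy onto a convex set, which cannot increase the divergence from any point *of the set*. In our setting $r_f$ lies outside the set.

Second, the natural family is the span of some sampled columns $r_f$. In entrywise $\ell_1$ error, such spans can be worse than the best rank-$S$ approximation by a polynomial factor in $S$ [SWZ17].

## 3 Techniques

Chen et al. [CDH+25] face the first difficulty when peeling hierarchical matrices, where error left by earlier levels contaminates later ones. They implement each level with the Generalized Nyström method: one sketch finds a range, and a second, much larger sketch solves a regression problem in it. The inherited error is a fixed object relative to the new sketches, so oversampling controls its effect. They obtain a recursion of the form

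$$\text{new error}\ \le\ (1+\beta)\,\big(\text{inherited error}+\text{optimal error of this level}\big).$$

We follow this design and prove a recursion of the same shape, with a logarithmic factor on the last term. Their theorems concern Gaussian sketches and the Frobenius norm, so each ingredient needs a replacement.

**Range approximation.** The first sketch is a sample of suffixes. We fit each sampled column using the current features, and we add the *gradient of the fitting loss* as a new feature, as in gradient boosting [Fri01]. A potential argument shows that polynomially many features match the best rank-$S$ error up to an arbitrarily small additive term. This removes the second difficulty.

**A perturbation bound for the regression.** The second sketch is a larger, independent sample of prefixes. On it we solve a clipped version of the relative entropy projection of [LM25]. The clipping uses the matching-loss device familiar from generalized linear models [KKKS11]. Lemma 5.5 bounds the effect of a target that lies outside the range, and it amplifies inherited error by only $1+O(\beta)$.

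**Direction.** We peel from the right because the factor $p(\sigma\mid h)$ in (2.1) is exactly what the oracle supplies. As a result, the reference measures $\pi_t$ are exact at every level.

## 4 The Sketched Peeling Algorithm

For Theorem 1.4 it is useful to learn only the marginal of the last $n\le T$ tokens. Theorem 1.3 is the case $n=T$.

### 4.1 Notation and parameters

Set

$$\beta=\frac1{8n},\qquad \delta=\Big(\frac{\varepsilon}{100\,nS|\Sigma|}\Big)^2,\qquad K=\frac{6S}\delta,\qquad L=\ln\frac{2K|\Sigma|}{\delta}.$$

Then $2\le L\le5\ln(100nS|\Sigma|/\varepsilon)$, and it follows that $39Ln\delta\le\varepsilon$. Define a grid of scales

$$\Lambda=\{(1+\delta)^{-i}:0\le i\le\lceil\log_{1+\delta}(|\Sigma|^n/\delta)\rceil\}$$

and sketch sizes

$$R=\lceil SK^2/\delta^2\rceil,\qquad m=R|\Lambda|,\qquad J=\lceil mK^2/\delta^2\rceil,\qquad N=\lceil K^3|\Sigma|^2e^L/\delta^3\rceil .$$

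All of these are polynomial in $n,S,|\Sigma|,1/\varepsilon$. Let $\psi(u)$ be the point of $[\delta,K]$ nearest to $u$. Let $\mathcal B$ be the Euclidean ball of radius $K$, in whichever dimension is current.

For $r\ge0$ and $u\in\mathbb R$ we use the Huber-type loss

$$\ell(r,u)=\max_{|s|\le1}\Big\{s(u-r)-\tfrac{\beta}{2}rs^2\Big\}. \tag{4.1}$$

Let $s(r,u)$ be a maximizer. For $r>0$ it is $(u-r)/(\beta r)$ clipped to $[-1,1]$, and for $r=0$ it is the sign of $u$. The optimal error of level $t$ is

$$\mathsf{opt}_t=\min_{\operatorname{rank}Q\le S}\sum_{h,f}\ell\big(P_t(h,f),Q(h,f)\big).$$

Both stages of the algorithm use the following routine. Its inputs are a vector $\phi(h)$ of at most $m$ features with values in $[-1,1]$, a function $g(h,u)$ with $|g|\le G$, and prefixes $h_1,\dots,h_J$.

> **SGD$(\phi,g,G)$.** Set $c_1=0$ and $\gamma=K/(G\sqrt{mJ})$. For $k=1,\dots,J$, let $c_{k+1}$ be the projection onto $\mathcal B$ of $c_k-\gamma\, g(h_k,c_k\cdot\phi(h_k))\,\phi(h_k)$. Return $c_1,\dots,c_J$.

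### 4.2 Range approximation

We cannot evaluate the normalization $\mu_t(f)$ in $r_f$, so we try every scale in $\Lambda$.

> **Algorithm 1 (features $\phi_t$ of level $t$).** Start with no features. Repeat for $R$ stages:
>
> 1. Draw $f\sim\mu_t$. Let $\phi$ be the features present at the start of this stage.
> 2. For each $\nu\in\Lambda$, put $y(h)=p(f\mid h)/\nu$. Run SGD$(\phi,g,1)$ with $g(h,u)=s(y(h),u)$ on $J$ fresh prefixes from $\pi_t$. Append the feature
> $$h\mapsto\frac1J\sum_{k=1}^J s\big(y(h),\,c_k\cdot\phi(h)\big).$$

To evaluate $\phi_t(h)\in[-1,1]^m$, compute the $R$ values $p(f\mid h)$ and then the features in order of creation. This takes polynomial time and involves no other level.

### 4.3 The learned model

> **Algorithm 2 (learning).** Run Algorithm 1 for each $t$ with $T-n<t<T$. Then, independently for each $t$ with $T-n<t\le T$, store the following.
>
> - *Prediction sketch.* Draw $N$ prefixes $h\sim\pi_t$, and store $h_t$ and $\phi_t(h)$.
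> - *Regression sketch*, if $t>T-n+1$. Draw $J$ prefixes $h\sim\pi_{t-1}$. Store $\phi_{t-1}(h)$, $p(\cdot\mid h)$, and $\phi_t(h\sigma)$ for every $\sigma$ with $p(\sigma\mid h)>0$. Also store a uniformly random index $k_t\in\{1,\dots,J\}$.
>
> The features $\phi_T$ are not needed and are omitted.

The stored tables define $\hat p$ as follows.

> **The model.** Start with $w_T\equiv1$. For $t=T,T-1,\dots,T-n+1$:
>
> 1. *Predict.* Let $\hat Z(\sigma)$ be the average of $\mathbf 1\{h_t=\sigma\}w_t(h)$ over the prediction sketch. Emit $x_t=\sigma$ with probability
> $$a(\sigma)=\frac{\hat Z(\sigma)+\delta/|\Sigma|}{\sum_{\sigma'}\hat Z(\sigma')+\delta}.$$
> Stop if $t=T-n+1$.
> 2. *Peel.* For $\sigma=x_t$, set $v_\sigma(h)=p(\sigma\mid h)\,w_t(h\sigma)/a(\sigma)$ and $\bar v=\psi(v_\sigma)$.
> 3. *Regress.* Run SGD$(\phi_{t-1},g,L)$ on the regression sketch with $g(h,u)=\ln(\psi(u)/\bar v(h))$. Set $w_{t-1}=\psi(c_{k_t}\cdot\phi_{t-1})$.

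The model evaluates $w_t$ and $\bar v$ only on stored prefixes, so it is explicit. The probability of a given string is the product of the values $a(x_t)$. Since $w_t\le K$, we always have

$$a(\sigma)\ge e^{-L}\qquad\text{and}\qquad v_\sigma\le Ke^L. \tag{4.2}$$

The state $w_t$ depends only on the suffix, the features, and the sketches of levels above $t$. In particular, it is independent of the sketches of level $t$.

## 5 Analysis

### 5.1 Preliminaries

**Lemma 5.1.** *The loss $\ell$ is nonnegative and positively homogeneous. It is convex in $u$, with subgradient $s(r,u)$. Moreover:*

1. $|u-r|-\beta r/2\le\ell(r,u)\le|u-r|$;
2. $|\ell(r,u)-\ell(r',u)|\le2|r-r'|$;
3. $\ell(r,u)\le(5/\beta)(\sqrt u-\sqrt r)^2$ *for $u\ge0$.*

*Proof.* Everything except the last item is immediate from (4.1). If $r>0$ and $u\le4r$, dropping the constraint on $s$ gives

$$\ell(r,u)\le\frac{(u-r)^2}{2\beta r}\le\frac9{2\beta}(\sqrt u-\sqrt r)^2.$$

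Otherwise $u\ge4r$, and $\ell(r,u)\le u-r\le3(\sqrt u-\sqrt r)^2$. ∎

The next lemma is the standard regret bound for gradient descent [Zin03].

**Lemma 5.2.** *Fix $\phi$, $g$, and $c^*\in\mathcal B$. Run SGD on independent samples from a distribution $\pi$, and write $u_k=c_k\cdot\phi$ and $u^*=c^*\cdot\phi$. Then*

$$\mathbb E\ \frac1J\sum_{k=1}^J\mathbb E_{h\sim\pi}\big[g(h,u_k(h))\,(u_k(h)-u^*(h))\big]\le G\delta .$$

*Proof.* Projection onto $\mathcal B$ does not increase the distance to $c^*$, so

$$\|c_{k+1}-c^*\|^2\le\|c_k-c^*\|^2-2\gamma\, g(h_k,u_k(h_k))\,(u_k-u^*)(h_k)+\gamma^2G^2m .$$

Sum over $k$ and use the independence of $h_k$ and $c_k$. The quantity in the lemma is at most $K^2/(2\gamma J)+\gamma G^2m/2=GK\sqrt{m/J}\le G\delta$. ∎

### 5.2 Range approximation

Fix a level $t$ and write $\pi=\pi_t$ and $\mu=\mu_t$. Norms and inner products of functions are taken with respect to $\pi$. We first show that a near-optimal approximation can be chosen with bounded factors.

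**Lemma 5.3.** *There are vectors $\alpha(h),b(f)\in\mathbb R^S$ with $\|\alpha(h)\|_1\le S/\delta$ and $\|b(f)\|_\infty\le3$ such that $u^\circ_f(h)=b(f)\cdot\alpha(h)$ satisfies*

$$|u_f^\circ|\le K/2\qquad\text{and}\qquad \mathbb E_{f\sim\mu}\mathbb E_\pi\,\ell(r_f,u^\circ_f)\le\mathsf{opt}_t+\delta .$$

*Proof.* Take an optimal $Q$ and put $u_f(h)=Q(h,f)/(\pi(h)\mu(f))$. By homogeneity, $\mathbb E_f\mathbb E_\pi\ell(r_f,u_f)\le\mathsf{opt}_t$. If $\mathbb E_\pi|u_f|>3$, then Lemma 5.1 gives

$$\mathbb E_\pi\ell(r_f,u_f)\ge3-1-\beta/2\ge1\ge\mathbb E_\pi\ell(r_f,0).$$

We may therefore replace every such $u_f$ by zero.

The functions $u_f$ span a subspace of $L^1(\pi)$ of dimension at most $S$. By Auerbach's lemma, it has a basis $\alpha_1,\alpha_2,\dots$ of unit vectors whose coordinate functionals have norm one. Pad this basis with zeros to length $S$. Then $u_f=b(f)\cdot\alpha$ with $\|b(f)\|_\infty\le3$, and $\mathbb E_\pi\|\alpha(h)\|_1\le S$.

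Finally, set $\alpha(h)=0$ whenever $\|\alpha(h)\|_1>S/\delta$. By Markov's inequality, these prefixes have probability at most $\delta$. Each of them now has average loss $\mathbb E_f\,\ell(r_f(h),0)\le\mathbb E_f\, r_f(h)=1$. ∎

**Lemma 5.4.** *The features produced by Algorithm 1 satisfy*

$$\mathbb E\ \mathbb E_{f\sim\mu}\ \min_{c\in\mathcal B}\ \mathbb E_\pi\,\ell(r_f,c\cdot\phi_t)\le\mathsf{opt}_t+8\delta .$$

*Proof.* Let $\phi$ be the features at the start of stage $j$, and define

$$e_j(f)=\min_{c\in\mathcal B}\mathbb E_\pi\ell(r_f,c\cdot\phi),\qquad V_j(u)=\min_c\big\{\|u-c\cdot\phi\|_2^2+\|c\|^2\big\}.$$

The second minimum is unconstrained. Both quantities are nonincreasing in $j$. Also $e_j(f)\le1$, and $V_j$ is a nonnegative quadratic form with $V_1(u)=\|u\|_2^2$. Write $e^\circ(f)=\mathbb E_\pi\ell(r_f,u_f^\circ)$.

Call $f$ *good* if $\mu(f)\ge\delta|\Sigma|^{-n}$. There are at most $|\Sigma|^n$ suffixes, so a random suffix is good with probability at least $1-\delta$.

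*One stage.* Condition on $\phi$ and on the suffix $f$ drawn in stage $j$, and suppose $f$ is good. Some $\nu\in\Lambda$ lies in $[\mu(f),(1+\delta)\mu(f)]$, and for this scale $\mathbb E_\pi|y-r_f|\le\delta$. Let $u_k=c_k\cdot\phi$ be the corresponding iterates and let $s_k=s(y,u_k)$. The appended feature is $\bar s=\frac1J\sum_ks_k$.

Let $c^\circ$ attain $V_j(u_f^\circ)$, and put $z=u^\circ_f-c^\circ\cdot\phi$. Comparing with $c=0$ shows that $\|c^\circ\|\le\|u_f^\circ\|_2\le K$, so $c^\circ\in\mathcal B$. Lemma 5.1(2), applied twice, and the subgradient inequality give

$$
\begin{aligned}
e_j(f)&\le\frac1J\sum_k\mathbb E_\pi\ell(y,u_k)+2\delta\\
&\le e^\circ(f)+4\delta+\frac1J\sum_k\langle s_k,u_k-u_f^\circ\rangle\\
&= e^\circ(f)+4\delta+\frac1J\sum_k\langle s_k,u_k-c^\circ\cdot\phi\rangle-\langle\bar s,z\rangle .
\end{aligned}
$$

Put $\xi_j=\langle\bar s,z\rangle$, and put $\xi_j=0$ if $f$ is not good. Apply Lemma 5.2 and average over $f$ and $\phi$. Together with Lemma 5.3, this yields

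$$\mathbb E\,\mathbb E_f\, e_j(f)\le\mathsf{opt}_t+7\delta+\mathbb E|\xi_j|. \tag{5.1}$$

*The potential.* Keep the coefficients $c^\circ$ and give the new feature $\bar s$ the coefficient $\xi_j/2$. Since $\|\bar s\|_2\le1$, this shows that $V_{j+1}(u^\circ_f)\le V_j(u_f^\circ)-\xi_j^2/2$. The difference $\Delta_j=V_j-V_{j+1}$ is a nonnegative quadratic form. By Cauchy–Schwarz,

$$\xi_j^2\le2\Delta_j\Big(\sum_ib_i(f)\alpha_i\Big)\le2\|b(f)\|_2^2\sum_i\Delta_j(\alpha_i)\le18S\sum_i\Delta_j(\alpha_i).$$

The sum over $j$ telescopes, so

$$\sum_{j=1}^R\xi_j^2\le18S\sum_i\|\alpha_i\|_2^2\le\frac{18S^3}{\delta^2}\le R\delta^2.$$

Hence the average of $|\xi_j|$ over the stages is at most $\delta$. Average (5.1) over $j$, and use $e_{R+1}\le e_j$. ∎

### 5.3 Perturbation bound for the regression

For nonnegative numbers and functions, respectively, define

$$d(r,w)=r\ln(r/w)-r+w\ge0,\qquad D(r,w)=\mathbb E_\pi\, d(r(h),w(h)),$$

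with $d(0,w)=w$. The function $\bar v$ in the next lemma is arbitrary, so it may carry any error inherited from earlier levels.

**Lemma 5.5.** *Fix features $\phi$, a density $r$ relative to $\pi$, a function $\bar v$ with values in $[\delta,K]$, and $c^*\in\mathcal B$. Let $w$ be the output of the Regress step on a fresh sketch from $\pi$. Then*

$$(1-2\beta)\,\mathbb E\,D(r,w)\le(1+2\beta)\,D(r,\bar v)+L\,\mathbb E_\pi\ell(r,c^*\cdot\phi)+L\delta .$$

*Proof.* Let $u=c_k\cdot\phi$ for the random index $k$, and let $u^*=c^*\cdot\phi$. Then $w=\psi(u)$, and $g=\ln(w/\bar v)$ satisfies $|g|\le L$. We argue pointwise in $h$.

If $u>K$, then $w=K$ and $g\ge0$. If $u<\delta$, then $w=\delta$ and $g\le0$. Otherwise $u=w$. In every case $gu\ge gw$. Also $gw=w\ln(w/\bar v)\ge w-\bar v$. Therefore

$$d(r,w)-d(r,\bar v)=-rg+w-\bar v\le g\,(u-u^*)+g\,(u^*-r). \tag{5.2}$$

Taking $s=g/L$ in (4.1) gives

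$$g\,(u^*-r)\le L\,\ell(r,u^*)+\frac{\beta}{2L}\,rg^2. \tag{5.3}$$

It remains to bound $rg^2$, and we may assume $r>0$. For every real $y$,

$$\min\{L,|y|\}^2\le(2+L)(e^y-1-y). \tag{5.4}$$

For $y\ge0$, this follows from $e^y-1-y\ge y^2/2$. For $y=-z<0$, the inequality $e^{-z}\ge(2-z)/(2+z)$ gives $e^y-1-y\ge z^2/(2+z)$. The right side is increasing in $z$, which proves (5.4).

Now put $y_1=\ln(w/r)$ and $y_2=\ln(\bar v/r)$. Then $d(r,w)=r(e^{y_1}-1-y_1)$, and likewise for $\bar v$. Since $g=y_1-y_2$ and $|g|\le L$, we have $|g|\le\min\{L,|y_1|\}+\min\{L,|y_2|\}$. Using (5.4) and $L\ge2$,

$$rg^2\le4L\,\big(d(r,w)+d(r,\bar v)\big).$$

Substitute this and (5.3) into (5.2), and take expectations. By Lemma 5.2, the term $g\,(u-u^*)$ contributes at most $L\delta$. ∎

### 5.4 Analysis of Algorithm 2

Let $f\sim\mu_t$ be independent of the learner's randomness. Let $w_t$ and $a$ be the state and the prediction of the model after reading $f$, and let $\theta$ be the true law of the token preceding $f$. Define

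$$\mathsf{err}_t=\mathbb E\,D(r_f,w_t),\qquad\mathsf{loss}_t=\mathbb E\,\mathrm{KL}(\theta\|a).$$

Both are finite, and $\mathsf{err}_T=0$. Put $\rho=(1+2\beta)/(1-2\beta)$.

**Lemma 5.6.** *For $T-n<t\le T$ we have $\mathsf{loss}_t\le\mathsf{err}_t+3\delta$. If also $t>T-n+1$, then*

$$\mathsf{err}_{t-1}\le\rho\,\big(\mathsf{err}_t-\mathsf{loss}_t+3L\,\mathsf{opt}_{t-1}+13L\delta\big).$$

*Proof.* *Prediction.* Condition on $f$ and $w_t$. Put $Z(\sigma)=\mathbb E_{\pi_t}[\mathbf 1\{h_t=\sigma\}w_t(h)]$ and $Z=\sum_\sigma Z(\sigma)$. By (2.1), wherever $r_{\sigma f}(h)>0$,

$$\frac{r_{\sigma f}(h)}{v_\sigma(h)}=\frac{r_f(h\sigma)}{w_t(h\sigma)}\cdot\frac{a(\sigma)}{\theta(\sigma)}.$$

Also $\mathbb E_{\pi_{t-1}}v_\sigma=Z(\sigma)/a(\sigma)$. Taking logarithms and averaging gives the identity

$$\mathrm{KL}(\theta\|a)+\sum_\sigma\theta(\sigma)D(r_{\sigma f},v_\sigma)=D(r_f,w_t)+\sum_\sigma\theta(\sigma)\frac{Z(\sigma)}{a(\sigma)}-Z .$$

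The variances of the estimates $\hat Z(\sigma)$ sum to at most $K^2/N$. By Chebyshev's inequality, all of the estimates are accurate to within $\delta/|\Sigma|$, except with probability $\delta/(Ke^L)$. When they are accurate, $Z(\sigma)/a(\sigma)\le Z+2\delta$ for every $\sigma$. Otherwise (4.2) gives $Z(\sigma)/a(\sigma)\le Ke^L$. Hence, with $\sigma\sim\theta$,

$$\mathsf{loss}_t+\mathbb E\,D(r_{\sigma f},v_\sigma)\le\mathsf{err}_t+3\delta. \tag{5.5}$$

Since $D\ge0$, the first claim follows. Note that $\sigma f$ has law $\mu_{t-1}$.

*Clipping.* Write $r=r_{\sigma f}$ and $v=v_\sigma$. Pointwise,

$$d(r,\bar v)-d(r,v)=r\ln(v/\bar v)+\bar v-v.$$

Where $v<\delta$, this is at most $\delta$. Where $v>K$, we use $K\ln(v/K)\le v-K$ and (4.2) to bound it by $L(r-K)_+$.

Let $u^\circ$ be the function from Lemma 5.3 at level $t-1$. If $r>K$, then

$$\ell(r,u^\circ)\ge r-K/2-\beta r/2\ge(r-K)/2.$$

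Thus $(r-K)_+\le2\ell(r,u^\circ)$ everywhere, and

$$\mathbb E\,D(r,\bar v)\le\mathbb E\,D(r,v)+\delta+2L(\mathsf{opt}_{t-1}+\delta). \tag{5.6}$$

*Regression.* Condition on $\sigma f$, the features, and $\bar v$. The regression sketch and the index $k_t$ are independent of these. Apply Lemma 5.5 with the $c^*\in\mathcal B$ that best fits $r$, and then apply Lemma 5.4:

$$\mathsf{err}_{t-1}\le\rho\,\big(\mathbb E\,D(r,\bar v)+L\,\mathsf{opt}_{t-1}+9L\delta\big).$$

Combine this with (5.5) and (5.6), and use $4\delta\le2L\delta$. ∎

**Theorem 5.7.** *Let $\bar p$ be the law of the last $n$ tokens under $p$. With $\operatorname{poly}(T,S,|\Sigma|,1/\varepsilon)$ time and conditional queries, one can find an explicit model with*

$$\mathbb E\,\mathrm{KL}(\bar p\|\hat p)\le6L\sum_{T-n<t<T}\mathsf{opt}_t+\varepsilon .$$

*Proof.* First suppose that queries return exact probabilities. By the chain rule, $\mathbb E\,\mathrm{KL}(\bar p\|\hat p)=\sum_t\mathsf{loss}_t$. Put $F_t=\mathsf{err}_t+\sum_{i>t}\mathsf{loss}_i$, so that $F_T=0$. Since $\rho\ge1$, Lemma 5.6 gives

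$$F_{t-1}\le\rho\,(F_t+3L\,\mathsf{opt}_{t-1}+13L\delta),\qquad\sum_t\mathsf{loss}_t\le F_{T-n+1}+3\delta .$$

We have $\rho\le1+2/(3n)$, so $\rho^n\le e^{2/3}<2$. Therefore

$$\mathbb E\,\mathrm{KL}(\bar p\|\hat p)\le6L\sum_t\mathsf{opt}_t+26Ln\delta. \tag{5.7}$$

Now suppose that queries return samples. As in [LM25], we simulate exact access to a nearby distribution. For each prefix $h$ of positive probability, let $p'(\cdot\mid h)$ be the empirical distribution of $\lceil T^2|\Sigma|/\delta^2\rceil$ independent samples from $p(\cdot\mid h)$. These samples are drawn when first needed and then remembered. They define a random distribution $p'$, on which we run Algorithm 2. No prefix of probability zero is queried, because the evaluation of $p'(f\mid h)$ stops at the first zero factor.

Coupling token by token gives $\mathbb E\|p-p'\|_1\le\delta$. Independence across prefixes gives $\mathbb E\,p'=p$. Let $\bar p'$ be the law of the last $n$ tokens under $p'$. By concavity, its expected entropy is at most the entropy of $\bar p$. By (4.2), $0\le-\ln\hat p\le nL$. Hence

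$$\mathbb E\,\mathrm{KL}(\bar p\|\hat p)\le\mathbb E\,\mathrm{KL}(\bar p'\|\hat p)+nL\delta .$$

By Lemma 5.1(2), replacing $p$ with $p'$ increases each $\mathsf{opt}_t$ by at most $2\delta$ in expectation. Applying (5.7) to $p'$, we obtain a total additive error of at most $39Ln\delta\le\varepsilon$. ∎

*Proof of Theorem 1.3.* Take $n=T$, so that $L=O(\lambda)$. By Lemma 5.1(1), $\mathsf{opt}_t\le\eta_t$. If $q$ has rank $S$, we may take its unfolding as $Q$. This gives $\eta_t\le2\,\mathrm{TV}(p,q)$ and, by Lemma 5.1(3), $\mathsf{opt}_t\le40T\,\mathrm H^2(p,q)$. Now apply Theorem 5.7. ∎

*Proof of Theorem 1.4.* We use the principle from [SKLV18] that forgetting the past costs at most $\ln S$. Split the positions into $B$ consecutive blocks of length $n=\min\{T,\lceil\kappa^{-1/3}\rceil\}$, with the last block possibly shorter. Let $p_b$ be the marginal of block $b$, and let $e$ be its last position. Apply Theorem 5.7 with $\varepsilon=\kappa$ to the law of the first $e$ tokens, obtaining a model $\hat p_b$ of $p_b$. Return $\hat p=\prod_b\hat p_b$. In each run, $L=O(\ln(S|\Sigma|/\kappa))$.

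*Error within a block.* Let $\kappa_b$ be the sum, over positions $i$ in block $b$, of

$$\mathbb E_{h\sim\pi_{i-1}}\mathrm{KL}\big(p(\cdot\mid h)\,\|\,q(\cdot\mid h)\big).$$

By the chain rule, $\sum_b\kappa_b\le\kappa T$. For a cut $t$ inside the block, take $Q(h,f)=\pi_t(h)\,q(f\mid h)$, where $f$ covers positions $t+1,\dots,e$. This matrix has rank at most $S$. Its divergence from the unfolding is at most $\kappa_b$, and hence so is its squared Hellinger distance. Lemma 5.1(3) gives $\mathsf{opt}_t\le40n\kappa_b$, so

$$\mathbb E\,\mathrm{KL}(p_b\|\hat p_b)\le240Ln^2\kappa_b+\kappa .$$

*Error between blocks.* Under $q$, the conditional laws of block $b$ given the preceding tokens span a space of dimension at most $S$. Choose a basis of maximum volume among them. By Cramer's rule, each of these laws is a combination of the basis with coefficients in $[-1,1]$. Each is therefore pointwise at most $S\bar q_b$, where $\bar q_b$ is the average of the basis.

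The first block needs no such factor, so $q\le S^{B-1}\prod_b\bar q_b$. The product of the marginals of $p$ minimizes $\mathrm{KL}(p\|\cdot)$ among product distributions. Therefore

$$\mathrm{KL}\Big(p\,\Big\|\prod_bp_b\Big)\le\mathrm{KL}\Big(p\,\Big\|\prod_b\bar q_b\Big)\le\kappa T+(B-1)\ln S .$$

Finally, $\mathrm{KL}(p\|\hat p)=\mathrm{KL}(p\|\prod_bp_b)+\sum_b\mathrm{KL}(p_b\|\hat p_b)$. Since $B-1\le\kappa^{1/3}T$ and $n^2\kappa\le4\kappa^{1/3}$, the theorem follows. ∎

**Remark 5.8 (Left-to-right models).** The model of Theorem 1.3 supplies exact conditional probabilities for the reversal of $\hat p$, and reversal preserves rank. Running the algorithm a second time, on this reversal, gives a left-to-right model $\hat p'$ at no further cost in queries. Apply the Hellinger bound of Theorem 1.3 to both runs, with $\varepsilon$ reduced by a polynomial factor. The triangle inequality then gives, for every rank-$S$ distribution $q$,

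$$\mathbb E\,\mathrm H^2(p,\hat p')\le O(\lambda^2T^4)\,\mathrm H^2(p,q)+\varepsilon .$$

## 6 Lower Bound

*Proof of Theorem 1.5.* Let $F:\{0,1\}^k\to\{0,1\}^k$ be a uniformly random function. Under $p_F$, the string is $0^T$ with probability $1-\eta$. Otherwise it is $(1,u,F(u))$ for a uniform $u\in\{0,1\}^k$.

The point mass at $0^T$ has rank one and is at total variation distance $\eta$ from $p_F$. Scaling it by $1-\eta$ shows that $\eta_t\le\eta$ for all $t$. For every $F$, the entropy of $p_F$ is

$$E_0=\eta\ln\frac1\eta+(1-\eta)\ln\frac1{1-\eta}+\eta k\ln2 .$$

The answer to a query depends on at most one value $F(u)$, and we may reveal that value in full. After $2^{k-1}$ queries, at least half of the values remain unrevealed. Given the transcript and the learner's randomness, these values are independent and uniform. A fresh string $x\sim p_F$ therefore has conditional entropy at least $E_0+\frac12\eta k\ln2$.

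Cross-entropy is at least entropy, so

$$\mathbb E\,\mathrm{KL}(p_F\|\hat p)=\mathbb E[-\ln\hat p(x)]-E_0\ge\tfrac12\eta k\ln2\ge\eta T/9 .$$

The last step uses $k\ge T/3$. Some fixed $F$ attains this bound. ∎

## 7 Outlook

Theorems 1.3 and 1.5 determine, up to one logarithm, the log-loss achievable in polynomial time at total variation distance $\eta$ from rank $S$. Several questions remain.

- Is total variation error $O(\eta)+\varepsilon$ achievable? Theorem 1.5 does not rule this out, because log-loss charges for the entropy of the corrupted strings.
- Can $\kappa^{1/3}$ in Theorem 1.4 be improved to $\kappa$?
- Can a left-to-right model attain the bounds of Theorem 1.3 directly?
- Our sketch sizes are large polynomials, chosen to keep the proofs short. The optimal query complexity is open.
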